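\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\SH}{\mathit{SH}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\LH}{\mathit{LH}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\Dir}{\mathrm{Dir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\iso}{\cong}
\newcommand{\mean}[1]{\langle #1 \rangle}

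\begin{document}
\title[Symplectic cohomology and formal loops]{Symplectic cohomology of affine varieties and formal loops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper is about the problem of reading off the symplectic cohomology of an affine variety from its equations. One route to symplectic cohomology goes through Lefschetz fibrations. The bimodule map studied in \cite{seidel12} arose in \cite{seidel06} in connection with a conjectural formula for the symplectic cohomology of the total space, and the surgery results of \cite{bee} supply formulae of that kind. Their input consists of the vanishing cycles and the holomorphic polygons bounded by them. For a variety given by polynomials, that information is rarely accessible. We will prove a formula whose input is the polynomials themselves, and in which no pseudo-holomorphic curves appear.

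Consider a smooth complete intersection
\[
X = \{f = 0\} \subset \C^N, \qquad f = (f_1,\dots,f_d),
\]
where the $f_i$ are polynomials and $df$ is onto at all points of $X$. A formal loop in $X$ is a solution of $f = 0$ in Laurent series. Bounding the order of the pole, and truncating both the series and the equation, one gets affine algebraic sets
\begin{equation} \label{eq:z}
Z(a,q,r) = \big\{ \gamma \in \big(t^{-a}\C[[t]]/t^r\C[[t]]\big)^N \;:\; f(\gamma) \equiv 0 \bmod t^q \big\}.
\end{equation}
For $r \gg q \gg a$, their Borel--Moore homology depends on $q$ and $r$ only through a shift in degree. Our main result is:

\begin{theorem*}
For every smooth affine complete intersection $X$, the symplectic cohomology with integer coefficients is
\[
\SH^k(X) \iso \varinjlim_a \, H^{\BM}_{2(Nr-dq)-k}\big(Z(a,q,r)\big), \qquad r \gg q \gg a.
\]
\end{theorem*}

The direct system is defined in Section \ref{subsec:truncated}, and the precise statement is Theorem \ref{th:main}. No assumption is made on the Kodaira dimension of $X$ or on its behaviour at infinity. The theorem applies, for instance, to all smooth affine hypersurfaces, and hence to complements of hypersurfaces in affine space and to Milnor fibres of weighted homogeneous singularities. It gives symplectic cohomology some properties which are invisible from its definition. Rationally, it is a direct limit of mixed Hodge structures. With finite coefficients, it does not change if one applies an automorphism of the field $\C$ to the equations. Its vanishing is equivalent to an explicit algebraic cycle being homologous to zero in one of the sets \eqref{eq:z}.

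The closest earlier results describe $\SH^*(X)$ in terms of a normal crossing compactification. There is a spectral sequence which starts with the cohomology of torus bundles over the strata at infinity \cite{biased,mclean12,gp}. Ganatra and Pomerleano \cite{gp} identify its first page by a logarithmic version of the Piunikhin--Salamon--Schwarz (PSS) map. The differentials count pseudo-holomorphic curves. For a smooth divisor, and under monotonicity assumptions, they have been expressed through Gromov--Witten invariants \cite{diogo-lisi}. In our formula, the same torus bundles occur (up to homotopy) as strata of \eqref{eq:z}, and the curve counts are replaced by the way in which those strata fit together.

The idea that Floer theory should be a semi-infinite homology theory of algebraic loop spaces goes back to Givental \cite{givental}; see also \cite{kv,ak}, and the renormalized Borel--Moore homology in \cite{bfn}. Budur's recent preprint \cite{budur} belongs to the same circle of ideas. We have not been able to compare its statements with ours in detail, and claim no priority for the shape of the formula. There is an analogous question for the monodromy of a hypersurface singularity and its contact loci, raised by Seidel \cite[Remark 2.7]{dl} and pursued in \cite{mclean19,bbln,bodega-poza}. McLean has described in lectures an approach to that question by a jet space version of the PSS map and a filtration argument, and our overall strategy is of the same kind. Matching Floer half-cylinders with holomorphic discs is reminiscent of \cite{abbondandolo-kang}. The main technical ingredients of our argument are a compactness theorem for curves with a pole of bounded order (Lemma \ref{th:bound}), and a sharp lower bound for the action of a meromorphic disc (Proposition \ref{th:disc}).

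We use integer coefficients, but the proof works with any coefficient ring. Gradings refer to the volume form $dx/df$, with the unit in degree zero. The standard foundations of Floer theory on exact symplectic manifolds (transversality, compactness, orientations, and gluing in one-dimensional moduli spaces) are taken for granted, see \cite{abouzaid15,co}. The isomorphism is one of graded groups; we do not discuss products. The complete intersection hypothesis is used to truncate the loop space uniformly, and we have not removed it.

\section{Geometry of the loop space} \label{sec:loops}

\subsection{Truncated loops} \label{subsec:truncated}
Write $\OO = \C[[t]]$ and $P = P(a,r) = (t^{-a}\OO/t^r\OO)^N$. In this section, $C$ stands for constants which depend only on the polynomials under discussion. If such a polynomial is evaluated on $t^{-a}\OO^N$, the result has a pole of order at most $Ca$, and changing the argument by $O(t^k)$ changes the result by $O(t^{k-Ca})$. In particular, \eqref{eq:z} makes sense for $r \geq q+Ca$.

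Since $X$ is affine, there is a polynomial map $\xi: \C^N \rightarrow \mathrm{Hom}(\C^d,\C^N)$ such that the entries of $df \circ \xi - \mathrm{Id}$ lie in the ideal $(f_1,\dots,f_d)$. Then
\begin{equation} \label{eq:taylor}
f(\gamma + \xi(\gamma)g) = f(\gamma) + g + R(\gamma,g),
\end{equation}
where each term of $R$ contains either two factors from $g$, or one from $g$ and one from $f(\gamma)$.

\begin{lemma} \label{th:hensel}
Let $r \gg q \gg a$.

(i) The map $(\delta,g) \mapsto \delta + \xi(\delta)g$ is a bijection
\[
\{\delta \in t^{-a}\OO^N : f(\delta) = 0\} \times t^q\OO^d \longrightarrow \{\gamma \in t^{-a}\OO^N : f(\gamma) \in t^q\OO^d\}.
\]
Each coefficient of its inverse is a polynomial in finitely many coefficients of $\gamma$.

(ii) The map $(\gamma,e) \mapsto \gamma + t^q\xi(\gamma)e$ is an isomorphism $Z(a,q+1,r) \times \C^d \rightarrow Z(a,q,r)$. Under it, $e$ corresponds to the $t^q$-coefficient of $f$.
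\end{lemma}

\proof For $g \in t^q\OO^d$, the map $T_g(\delta) = \delta + \xi(\delta)g$ is the identity plus a $t$-adic contraction of $t^{-a}\OO^N$. Hence it is bijective, its inverse is found by iteration, and both preserve congruences modulo any power of $t$. Suppose that $f(\gamma) = O(t^q)$, and set $\delta = T_g^{-1}(\gamma)$. Then $f(\delta) = O(t^{q-Ca})$. By \eqref{eq:taylor}, $f(\delta) = f(\gamma) - g - R(\delta,g)$, where the last term is $O(t^{q+1})$ and is a contraction as a function of $g$. There is therefore exactly one $g$ for which $f(\delta) = 0$, again found by iteration. This proves (i). The same formula, with $g = t^q e$, proves (ii). \qed

Obviously, $Z(a,q,r+1) = Z(a,q,r) \times \C^N$. This and Lemma \ref{th:hensel}(ii) identify the groups $H^{\BM}_{2(Nr-dq)-k}(Z(a,q,r))$ for all $r \gg q \gg a$. Concretely, one increases $r$ by taking the preimage of a cycle, and increases $q$ by intersecting it with the zero set of the next coefficient of $f$. These identifications commute with pushforward along the closed embeddings $Z(a,q,r) \subset Z(a+1,q,r)$.

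\begin{definition}
The {\em loop homology} of $X$ is
\[
\LH^k(X) = \varinjlim_a H^{\BM}_{2(Nr-dq)-k}(Z(a,q,r)).
\]
\end{definition}

\begin{example}
The set $Z(0,q,r)$ is an affine bundle over $X$, of dimension $Nr-dq$. Hence, the term $a = 0$ is $H^k(X)$. For $X = \C^N$, the $a$-th term is a single copy of $\Z$ in degree $-2Na$, and the limit vanishes. For $X = \{x_1x_2 = 1\} \iso \C^*$, the set $Z(a,q,r)$ has one connected component for each value in $[-a,a]$ of the order of $x_1$. Each is an affine bundle over $\C^*$ of dimension $2r-q$, and the limit is $\bigoplus_{\Z} H^*(S^1)$. These answers agree with the known symplectic cohomology groups.
\end{example}

\subsection{Strata}
Fix a smooth projective compactification $\bar{X}$, whose boundary $D = \bigcup_j D_j$ has simple normal crossings and supports an ample divisor with positive coefficients. Choose numbers $w_j > 0$ which are linearly independent over $\Q$, and such that $\sum_j w_jD_j$ lies in the ample cone. Let $D_I^\circ$ be the set of points which lie on $D_j$ exactly for $j \in I$; in particular, $D_\emptyset^\circ = X$. Let $N_I \rightarrow D_I^\circ$ be the $(\C^*)^I$-bundle formed by nonzero normal vectors to the $D_j$, $j \in I$.

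A formal loop $\delta$ extends to an arc in $\bar{X}$. Its {\em type} is the vector $v = (v_j)$ of intersection multiplicities with the $D_j$, and its {\em weight} is
\[
\kappa(v) = \textstyle\sum_j w_jv_j.
\]
The weights form a discrete set, and each weight determines the type. Whenever a type $v$ is being considered, $I$ denotes its support. The arc has a {\em centre} $\delta(0) \in D_I^\circ$, and a {\em leading term} in $N_I$.

If $\sum_j u_jD_j$ is a very ample divisor, its sections are polynomial functions $s_0 = 1,s_1,\dots,s_l$ on $X$. The number $\nu = \sum_j u_jv_j$ is the maximal pole order of the $s_i(\delta)$, and the arc is
\begin{equation} \label{eq:arc}
[t^\nu s_0(\delta) : \cdots : t^\nu s_l(\delta)].
\end{equation}
Moreover, $w$ is a positive linear combination of finitely many such vectors $u$. It follows that a set of loops has bounded weight if and only if it has bounded pole order. It also follows that for loops of pole order $\leq a$, the type and leading term depend only on $\delta \bmod t^{Ca}$. By Lemma \ref{th:hensel}(i), they are therefore well-defined for points of $Z(a,q,r)$.

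From now on, $c$ denotes a positive number which is not a weight. Given $c$, we always take $a$ so large that all loops of weight $\leq c$ have pole order $\leq a$, and then $r \gg q \gg a$. Write $Z^c \subset Z(a,q,r)$ for the subset of points of weight $\leq c$, and $Z_v \subset Z^c$ for those of type $v$.

\begin{lemma} \label{th:strata}
$Z^c$ is a closed subvariety. Each $Z_v$ is a smooth locally closed subvariety, and the leading term map $Z_v \rightarrow N_I$ is a surjective submersion with contractible fibres. At a point represented by a loop $\delta$ in $X$, the tangent space of $Z_v$ consists of the classes mod $t^r$ of $\dot\delta + \xi(\delta)g$. Here, $g \in t^q\OO^d$, and $\dot\delta$ is a first order deformation of $\delta$ as an arc of type $v$.
\end{lemma}

\proof The pole order of a polynomial function is lower semicontinuous in the Zariski topology. Hence, the same holds for the weight. This shows that $Z^c$ is closed and $Z_v$ locally closed.

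Take $r' \gg r$. Let $\tilde{Z}_v$ be the variety of pairs consisting of an $r'$-jet $\delta$ of an arc of type $v$ in $\bar{X}$, and a class $g \in (t^q\OO/t^{r'}\OO)^d$. In local coordinates adapted to $D$, one sees that this is a bundle over $N_I$ whose fibres are affine spaces. The formula $\delta + \xi(\delta)g$ defines a morphism $\tilde{Z}_v \rightarrow Z_v$ over $N_I$. This morphism has a section. Namely, choose an affine splitting of $t^{-a}\OO^N \rightarrow P$, apply Lemma \ref{th:hensel}(i), and then use \eqref{eq:arc}, in which $\nu$ is constant along $Z_v$. Hence, $Z_v$ is a holomorphic retract of $\tilde{Z}_v$ over $N_I$. A holomorphic retract of a manifold is a manifold \cite{cartan}, and the retraction is a submersion along it. The fibres of $Z_v \rightarrow N_I$ are retracts of affine spaces. For the last statement, choose the splitting so that its image contains $\delta$. \qed

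The isomorphism from Lemma \ref{th:hensel}(ii) preserves types. Hence, the groups
\[
\LH^k_c = H^{\BM}_{2(Nr-dq)-k}(Z^c)
\]
are independent of $(a,q,r)$. Because the filtrations by weight and by pole order are cofinal in each other,
\begin{equation} \label{eq:lh-limit}
\LH^k(X) = \varinjlim_c \LH^k_c.
\end{equation}

\section{Geometry near infinity} \label{sec:infinity}

\subsection{Geometric data}
We normalize $d^c$ so that $dd^c\log|t|^2$ is the Dirac measure. The mean of a function over the unit circle is denoted by $\mean{\cdot}$, and integration over that circle (anticlockwise) by $\oint$. Near a point of $D_I^\circ$, we use holomorphic coordinates $(y,z)$, with $z = (z_j)_{j \in I}$ and $D_j = \{z_j = 0\}$. Fix $\beta = 1/4$. Our K\"ahler metric will have cone singularities along $D$, which make the components of that divisor asymptotically orthogonal.

\begin{lemma} \label{th:data}
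There are smooth functions $\psi$, $\rho_j > 0$ and $h > 0$ on $X$ with the following properties. Set $h_I = h\prod_{j \in I}\rho_j$ and $\omega_0 = dd^c\psi$.

(i) The following functions extend smoothly over each point of $D_I^\circ$: $\psi + \sum_{j \in I}w_j\log|z_j|^2$; $\log\rho_j - \beta\log|z_j|^2$ for $j \in I$; $\log\rho_j$ for $j \notin I$; and $\log h_I$.

(ii) Each $h_I|D_I^\circ$ is a proper Morse function with finitely many critical points $p$, whose critical values $e_p$ are distinct.

(iii) These points are the centres of disjoint coordinate charts $U_p$. In $U_p$, one has $\rho_j = |z_j|^{2\beta}$ for $j \in I$, the other $\rho_j$ are constant, and $h_I = e_p + Q(y)$ for a nondegenerate real quadratic form $Q$.

(iv) $\omega_0$ is a K\"ahler form on $\bar{X}$ outside a compact subset of $\bigcup_p U_p$. On $U_p$, it is bounded below by a positive multiple of $dd^c|y|^2$. On a smaller ball $U_p'$ around $p$, it is equal to $dd^c|y|^2$.

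(v) There is a constant $C_1$ such that $\pm dd^c\log\rho_j \leq C_1\omega_0$ and $\pm dd^c\log h_I \leq C_1\omega_0$ for all $j$ and $I$, and $C_1\sum_j\max\rho_j \leq \frac12$.
\end{lemma}

\proof Start with $\rho_j = \|s_{D_j}\|^{2\beta}$, for any metrics on the line bundles $\OO(D_j)$ and their canonical sections. Take $h\prod_j\rho_j$ to be a generic smooth positive function on $\bar{X}$. Near a point of $D_j$ with $j \notin I$, the derivative $z_j\partial_{z_j}\log h_I$ is close to $-\beta$. Hence, the critical set of $h_I|D_I^\circ$ is compact, and (ii) holds.

Near $p \in D_I^\circ$, replace the smooth functions associated to the $\rho_j$ in (i) by their values at $p$. Replace $h_I$ by the quadratic Taylor polynomial of $h_I|D_I^\circ$. Cut these changes off in a small ball. They are bounded in $C^1$ as the ball shrinks, and the change to $h_I|D_I^\circ$ is $C^2$-small. Therefore, they create no new critical points on $D_I^\circ$, nor (by the previous observation) on the larger strata. After rescaling the $z_j$, we get (iii).

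By ampleness, there is a $\psi$ as in (i) for which $\omega_0$ is K\"ahler on $\bar{X}$. Near $p$, write $\psi + \sum_{j \in I}w_j\log|z_j|^2$ as the sum of a pluriharmonic function, a small positive multiple of $|y|^2$, and a strictly plurisubharmonic function with a nondegenerate minimum at $p$. Compose the last summand with a convex nondecreasing function, which is constant near the minimum value and equal to the identity slightly above it. After rescaling $y$, this gives (iv).

The forms in (v) extend smoothly to $\bar{X}$. On $U_p$, they involve only the variables $y$. Hence, $C_1$ exists. Multiplying all $\rho_j$ by a small constant (and rescaling the $z_j$ once more) achieves the last inequality. \qed

Set
\[
\Psi = \psi + \textstyle\sum_j\rho_j, \qquad \lambda = d^c\Psi, \qquad \omega = d\lambda.
\]
We have $dd^c\rho_j = \rho_j(d\log\rho_j \wedge d^c\log\rho_j + dd^c\log\rho_j)$. Together with (iii)--(v), this shows that $\omega$ is a K\"ahler form on $X$, bounded below by a K\"ahler form on $\bar{X}$. Consider the linear interpolation between $\Psi$ and the unmodified $\psi$ from the proof above. It consists of exhausting strictly plurisubharmonic functions without critical points near $D$, as one sees by applying $z_j\partial_{z_j}$. Hence, $\lambda$ lies in the deformation class which defines $\SH^*(X)$ \cite[Section 4b]{biased}. Let $Y$ be its Liouville vector field, which is a positive constant multiple of $\nabla\Psi$.

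\begin{lemma} \label{th:gradient}
The vector field $\nabla\log h$ extends continuously to $\bar{X}$. The zeros of the extension are the critical points $p$ from Lemma \ref{th:data}. Moreover, there is a constant $C$ such that
\[
Y(\log h) \geq C^{-1}\textstyle\sum_j\rho_j^{-1} - C.
\]
\end{lemma}

\proof We work near a point of $D_I^\circ$, with $j,k \in I$, and with $|\cdot|$ the Euclidean norm in the coordinates. Set $\alpha_j = \partial\log\rho_j$. The Levi form of $\Psi$ is $L = L_0 + \sum_j\rho_j\,\alpha_j \otimes \bar\alpha_j$, where $L_0$ extends continuously over $D$ and is positive definite on $TD_I^\circ$. Up to a constant, the gradient is the $(1,0)$-vector field $V$ with $L(\cdot,V) = \partial\log h$. Explicitly,
\begin{equation} \label{eq:v}
L_0(\cdot,V) + \textstyle\sum_j b_j\alpha_j = \partial\log h_I, \qquad b_j = 1 + \rho_j\overline{\alpha_j(V)}.
\end{equation}
Insert $z_k\partial_{z_k}$, on which $\alpha_j$ takes the value $\beta\delta_{jk} + O(|z_k|)$. This shows that $b_k = O(|z_k|)(1+|V|)$. Since $\beta\,dz_j(V)/z_j = \alpha_j(V) + O(|V|)$, it follows that
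\[
dz_j(V) = O(|z_j|^{1-2\beta})(1+|V|).
\]
Now insert the vectors $\partial_y$ into \eqref{eq:v}. Positivity of $L_0$ in those directions shows that $V$ is bounded. It then shows that as one approaches $D_I^\circ$, $V$ converges to the gradient of $\log h_I|D_I^\circ$ with respect to $L_0$. Finally, $b_j \rightarrow 0$ means that $\rho_j\alpha_j(V) \rightarrow -1$. The inequality follows, because $\partial\Psi = \sum_j(\rho_j - w_j/\beta)\alpha_j + O(1)$. \qed

As a consequence, any sufficiently large sublevel set of $h$ is a Liouville domain. Fix one of them, $W_0$. The Liouville flow embeds $X$ into the completion $\hat{X}$ of $W_0$. Write $\Lambda W$ for the image of a subset $W \subset \hat{X}$ under that flow for time $\log\Lambda$. By Lemma \ref{th:gradient}, $Y(\log h)$ is bounded below near $D$ by a multiple of a positive power of $h$. Hence, $h$ blows up along flow lines within a bounded time, and
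\begin{equation} \label{eq:lambda}
X \subset \Lambda W_0 \quad \text{for some $\Lambda > 1$.}
\end{equation}

\subsection{Periodic orbits}
We parametrize loops by the unit circle, with time $\theta$ running clockwise: $t = \exp(-2\pi i\theta)$. The usual action functional $\int -x^*\lambda + H\,d\theta$ is then
\[
\A(x) = \textstyle\oint x^*\lambda + \mean{H(x)}.
\]
Floer trajectories are maps defined on $\C^*$, with input at $t = 0$ and output at $t = \infty$, and the action increases with $|t|$. The action of a one-periodic orbit is the mean of $H - Y(H)$ along it.

For the rest of this section, fix $c$, and take $H = \epsilon h$ with $\epsilon > 0$ small. For a type $v$, define
\begin{equation} \label{eq:mv}
m_v(e) = (1+|I|)\Big(\epsilon\,e\prod_{j \in I}\beta v_j\Big)^{1/(1+|I|)}.
\end{equation}
This goes to zero with $\epsilon$. The inequality of arithmetic and geometric means says that
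\begin{equation} \label{eq:amgm}
F_v \stackrel{\mathrm{def}}{=} \textstyle\sum_{j \in I}\beta v_j\rho_j + H \geq m_v(h_I),
\end{equation}
with equality exactly where $\beta v_j\rho_j = H$ for all $j \in I$.

Given a critical point $p \in D_I^\circ$, a {\em standard disc} of type $v$ at $p$ is a map from the closed unit disc to $U_p'$ of the form $y = 0$, $z_j = \mathit{const} \cdot t^{v_j}$, for which $\beta v_j\rho_j = H$ on the unit circle. These equations determine the absolute values of the constants, which go to zero with $\epsilon$. So, the standard discs form a torus of dimension $|I|$.

\begin{lemma} \label{th:orbits}
For small $\epsilon$, the one-periodic orbits of $H$ with action $\geq -c$ are precisely the boundaries of the standard discs with $\kappa(v) < c$. They are Morse--Bott nondegenerate, and have action $-\kappa(v) + m_v(e_p)$.
\end{lemma}

\proof Take a sequence of such orbits, with $\epsilon \rightarrow 0$. The function $H$ is constant along each of them, and the action is $H\mean{1 - Y(\log h)}$. The values of $H$ must go to zero. Otherwise, $h \rightarrow \infty$ on a subsequence, and Lemma \ref{th:gradient} shows that the action goes to $-\infty$. The Hamiltonian vector field is a constant multiple of $H\,i\nabla\log h$. By Lemma \ref{th:gradient}, a subsequence of the orbits shrinks to a point of $\bar{X}$. A continuous vector field has no closed orbits near a point where it is nonzero. Hence, the limit is one of the points $p$.

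On $U_p'$, up to an exact form,
\[
\lambda = d^c|y|^2 + \sum_{j \in I}(\beta\rho_j - w_j)\frac{d\arg z_j}{2\pi}, \qquad H = \epsilon\,\frac{e_p + Q(y)}{\prod_{j \in I}\rho_j}.
\]
The flow preserves the $\rho_j$. It moves $y$ by the linear flow of $Q$, at a speed which goes to zero, so a periodic orbit has $y = 0$. It rotates $z_j$ with frequency $H/(\beta\rho_j)$, which must be a positive integer $v_j$. The action is $-\kappa(v) + (1+|I|)H$, which equals $-\kappa(v) + m_v(e_p)$. Since $H \rightarrow 0$ and $c$ is not a weight, the action bound amounts to $\kappa(v) < c$. The Morse--Bott property holds because $Q$ and the Hessian of $H$ in the variables $\rho_j$ are nondegenerate. \qed

\subsection{The action of a disc}
A {\em disc of type $v$} is a map $\gamma$ from the closed unit disc to $\bar{X}$, of class $W^{1,4}$ and holomorphic in the interior, which meets $D$ at most at $t = 0$, with multiplicities $v$. Write $\A(\gamma)$ for the action of its boundary. By Stokes,
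\begin{equation} \label{eq:stokes}
\A(\gamma) = -\kappa(v) + \textstyle\int\gamma^*\omega + \mean{H(\gamma)}.
\end{equation}

Let $B_p \subset D_I^\circ$ be the closed ball $\{Q \leq \delta_0\}$ in the positive eigenspace of $Q$, which is a piece of the ascending manifold of $p$. Here, $\delta_0 > 0$ is fixed independently of $\epsilon$. It should be so small that $B_p \subset U_p'$, and that the critical values of each $h_I|D_I^\circ$ differ by more than $2\delta_0$.

\begin{proposition} \label{th:disc}
The following holds for small $\epsilon$. Let $\gamma$ be a disc of type $v$, with $\kappa(v) < c$, and let $p \in D_I^\circ$ be a critical point such that
\[
\A(\gamma) \leq -\kappa(v) + m_v(e_p + \delta_0/2).
\]
Then $h_I(\gamma(0)) < e_p + \delta_0$. If in addition $\gamma(0) \in B_p$, then $\A(\gamma) \geq -\kappa(v) + m_v(e_p)$, with equality only for the standard discs at $p$.
\end{proposition}

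\proof Let $\mu$ be the nonnegative measure $\gamma^*\omega_0$ on the disc, and $|\mu|$ its total mass. Then $\oint\gamma^*d^c\psi = -\kappa(v) + |\mu|$. We first claim that for every $j$,
\begin{equation} \label{eq:flux}
\textstyle\oint\gamma^*d^c\rho_j \geq \beta v_j\mean{\rho_j(\gamma)} - C_1(\max\rho_j)|\mu|.
\end{equation}
By passing to slightly smaller discs, we may assume that $\gamma$ is smooth up to the boundary. The function $\phi = \log\rho_j(\gamma) - \beta v_j\log|t|^2$ is smooth, and $dd^c\phi \geq -C_1\mu$. Let $G$ be the solution of $dd^cG = C_1\mu$ which vanishes on the boundary. Then $e^{\phi+G}$ is subharmonic, and agrees with $\rho_j(\gamma)$ on the boundary. Therefore,
\[
0 \leq \textstyle\oint d^ce^{\phi+G} = \oint\rho_j(\gamma)\,d^c\phi + \oint\rho_j(\gamma)\,d^cG.
\]
The first integral on the right is $\oint\gamma^*d^c\rho_j - \beta v_j\mean{\rho_j(\gamma)}$. In the second one, $d^cG$ is a nonnegative measure on the circle, of mass $C_1|\mu|$. This proves \eqref{eq:flux}. Summing over $j$ and using Lemma \ref{th:data}(v), we get
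\begin{equation} \label{eq:first-bound}
\A(\gamma) + \kappa(v) \geq \textstyle\frac12|\mu| + \mean{F_v(\gamma)}.
\end{equation}

The function $\log h_I(\gamma)$ is smooth in the whole open disc. By Green's formula,
\[
\mean{\log h_I(\gamma)} \geq \log h_I(\gamma(0)) - C_1T, \qquad T = \textstyle\int\log(1/|t|^2)\,d\mu.
\]
Since $m_v(e)$ is a convex increasing function of $\log e$, \eqref{eq:amgm} and Jensen's inequality give
\begin{equation} \label{eq:jensen}
\mean{F_v(\gamma)} \geq m_v\big(e^{-C_1T}h_I(\gamma(0))\big).
\end{equation}

By \eqref{eq:stokes} and our assumption, the area of $\gamma$ with respect to a K\"ahler metric on $\bar{X}$ goes to zero with $\epsilon$. The mean value inequality for holomorphic curves of small area \cite[Lemma 4.3.1]{ms} shows that $d\gamma$ goes to zero uniformly on $\{|t| \leq 1/2\}$. Hence $T \rightarrow 0$, uniformly in $\gamma$. The first assertion now follows from \eqref{eq:first-bound} and \eqref{eq:jensen}.

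Suppose that $\gamma(0) \in B_p$. Then $\gamma$ maps $\{|t| \leq 1/2\}$ to $U_p'$. On that smaller disc, the density of $\mu$ is a constant multiple of $|dy/dt|^2$, hence subharmonic. It follows that $T \leq C|\mu|$ for a universal constant $C$. Because $m_v(e_p+\delta_0)$ goes to zero with $\epsilon$, \eqref{eq:jensen} implies that
\begin{equation} \label{eq:sharp}
\mean{F_v(\gamma)} \geq m_v\big(h_I(\gamma(0))\big) - \textstyle\frac14|\mu| \geq m_v(e_p) - \frac14|\mu|.
\end{equation}
Together with \eqref{eq:first-bound}, this proves the lower bound.

If equality holds, then $\mu = 0$ and $\gamma(0) = p$. By Lemma \ref{th:data}(iv), $\gamma$ lies in $U_p$ and has $y = 0$. Equality must also hold in \eqref{eq:amgm} along the boundary, which fixes the values of the $|z_j|$ there. Since $z_j/t^{v_j}$ is holomorphic and nowhere zero, it is constant. \qed

\subsection{Breaking the symmetry} \label{subsec:break}
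Keep $\epsilon$ fixed. For each $I$, choose a Morse function $\sigma \geq 0$ on $(\R/2\pi\Z)^I$ with distinct critical values. The tori swept out by the orbits from Lemma \ref{th:orbits} are pairwise disjoint. Near the one associated to $(v,p)$, add to $H$ the time-dependent term
\[
\eta\,\chi(y,\rho)\,\sigma\big((\arg(z_j/t^{v_j}))_{j \in I}\big).
\]
Here $\eta > 0$ is small, and $\chi \geq 0$ is a cutoff function equal to $1$ near the torus. Call the result $H_\eta$, and its action functional $\A_\eta$. By the usual Morse--Bott argument \cite{pozniak}, the orbits of $H_\eta$ with action $\geq -c$ are nondegenerate. They correspond to triples $x = (v,p,o)$, where $o$ is a critical point of $\sigma$. Each is the boundary of a standard disc $\gamma_x$, and
\begin{equation} \label{eq:actions}
\A_\eta(x) = -\kappa(v) + m_v(e_p) + \eta\,\sigma(o).
\end{equation}

A disc of type $v$ in $U_p'$ can be written as $(y(t),\, z_j = t^{v_j}e^{\varphi_j(t)})$, with $y$ and $\varphi$ holomorphic. The arguments of its leading term are $\vartheta = \mathrm{im}\,\varphi(0)$.

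\begin{lemma} \label{th:local}
There is a neighbourhood of the standard discs at $p$, with respect to the uniform norm of $(y,\varphi)$, such that the following holds for all small $\eta$. Any $\gamma$ in that neighbourhood with $\gamma(0) \in B_p$ satisfies
\[
\A_\eta(\gamma) \geq -\kappa(v) + m_v(e_p) + \eta\,\sigma(\vartheta).
\]
Moreover, the second variation of $\A_\eta$ at $\gamma_x$ is positive definite on the space of holomorphic $(\dot{y},\dot\varphi)$ such that
\begin{equation} \label{eq:constraint}
\dot{y}(0) \in T_pB_p, \qquad \mathrm{im}\,\dot\varphi(0) \in \text{the positive eigenspace of $D^2_o\sigma$.}
\end{equation}
\end{lemma}

\proof For holomorphic $g$, write $\Dir(g) = \int dd^c|g|^2$. Expanding in power series shows that $\Dir(g) \geq \mean{|g-g(0)|^2}$. In our chart, $|\mu| = \Dir(y)$ and
\[
\A(\gamma) + \kappa(v) = \Dir(y) + \textstyle\sum_j\Dir(e^{\beta\varphi_j}) + \mean{F_v(\gamma)}.
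\]
The proof of \eqref{eq:sharp} applies to $\gamma$. Hence, $\A(\gamma) + \kappa(v) \geq m_v(e_p) + C^{-1}(\Dir(y) + \Dir(\varphi))$, where $C$ is independent of $\eta$. Since $\mathrm{im}\,\varphi - \vartheta$ has mean zero, Taylor expansion gives $\mean{\sigma(\mathrm{im}\,\varphi)} \geq \sigma(\vartheta) - C\,\Dir(\varphi)$. For small $\eta$, we get the desired inequality, with an additional term $(2C)^{-1}(\Dir(y) + \Dir(\varphi))$ on the right.

That term shows that the second variation is positive on variations which vanish at $t = 0$. By rotational symmetry, those are orthogonal to the constant variations. On constants, the second variation is the Hessian of $F_v + \eta\sigma$. That Hessian is block diagonal: it consists of a positive multiple of $Q$, a positive definite form in $\mathrm{re}\,\varphi$, and $\eta D^2_o\sigma$. \qed

\section{From loops to Floer cochains} \label{sec:map}

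\subsection{Filtered symplectic cohomology}
A time-dependent Hamiltonian on $\hat{X}$ is {\em admissible} if, outside a compact subset, it is either an increasing affine function of the radial coordinate of $W_0$, whose slope is not the period of a Reeb orbit, or a constant $>1$. Suppose that $-c$ and $1$ are not critical values of the action. We write $\HF^*_c(H)$ for Floer cohomology in the action window $(-c,1)$. As usual, degenerate orbits in the window are dealt with by a small perturbation. For a Liouville domain $W \subset \hat{X}$ whose completion is $\hat{X}$, set
\[
\SH^*_c(W) = \varinjlim\HF^*_c(H),
\]
where the limit is over admissible $H$ with $H|W \leq 0$, and uses monotone continuation maps. We recall the standard properties of these groups \cite{viterbo,co}. There are commuting maps which increase $c$, and which restrict to a smaller $W$. The direct limit as $c \rightarrow \infty$ is $\SH^*(X)$, for any $W$. If $c$ is not a period, $\SH^*_c(W)$ is the Floer cohomology of a Hamiltonian of slope $c$ in the radial coordinate of $W$. Finally, for $\Lambda \geq 1$,
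\begin{equation} \label{eq:scaling}
\SH^*_c(\Lambda^{-1}W) \iso \SH^*_{\Lambda c}(W),
\end{equation}
and this identifies restriction from $W$ to $\Lambda^{-1}W$ with the map which increases $c$ to $\Lambda c$.

\subsection{A priori bounds}
Call $H$ {\em tall} if $H \geq 0$, and if $H$ is equal to a constant $b > c+1$ outside a compact subset of $X$. Choose $R$ so that this holds on a neighbourhood of $\{\Psi \geq R\}$. We use almost complex structures which agree with the complex structure of $X$ on that neighbourhood. By the maximum principle, the complex underlying $\HF^*_c(H)$ can then be computed inside $X$.

Let $x$ be a generator of that complex. Define $\K(x)$ to be the space of maps $u: \C^* \rightarrow X$, locally of class $W^{1,4}$, such that
\begin{equation} \label{eq:hybrid}
\left\{
\begin{aligned}
& \text{on $\{0 < |t| < 1\}$, $u$ is holomorphic;} \\
& \text{at $t = 0$, $u$ is meromorphic, of weight $\kappa \leq c$;} \\
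& \text{on $\{|t| > 1\}$, $u$ satisfies Floer's equation, with limit $x$ at $\infty$.}
\end{aligned}
\right.
\end{equation}
In the last line, the almost complex structure is that of $X$ near $|t| = 1$, and is the one used in the Floer complex for large $|t|$. Altogether, this is a Cauchy--Riemann equation whose inhomogeneous term is switched on discontinuously along the unit circle. The discontinuity does not affect the $W^{1,4}$ theory.

Consider the action of the restriction of $u$ to circles around the origin, omitting the Hamiltonian term for radius $<1$. This starts at $-\kappa$, and is nondecreasing as a function of the radius. In particular, if $\gamma$ is the restriction of $u$ to the unit disc, then
\begin{equation} \label{eq:monotone}
-\kappa \leq \A(\gamma) \leq \A(x).
\end{equation}
The second inequality is strict unless $u$ is stationary on $\{|t| \geq 1\}$.

\begin{lemma} \label{th:bound}
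Every $u \in \K(x)$ satisfies $\Psi(u) \leq R + 7c$ on $\{|t| \geq 1\}$.
\end{lemma}

\proof The function $\phi = \max(\Psi(u) - R,0)$ is subharmonic on $\C^*$. It vanishes near $\infty$, and $\phi + \kappa\log|t|^2$ is bounded near $0$. Its maximum $M(s)$ and its mean over the circle $|t| = e^s$ are therefore convex nonincreasing functions of $s$, with slopes $\geq -2c$.

Suppose that $\phi > 0$ on an entire circle with $s > 0$. The integral of $u^*\lambda$ over that circle is half the slope of the mean. Hence, the action on the circle is at least $b - c > 1$, which contradicts $\A(x) < 1$. It follows that $\phi$ has a zero on each such circle.

We now use the Milloux--Schmidt inequality \cite[Chapter 6]{hayman}. It says the following: if a subharmonic function on the unit disc is $\leq 1$, and its infimum on each circle around the origin is $\leq 0$, then its value at $\tau$ is at most $(4/\pi)\arctan\sqrt{|\tau|}$. Applying this in the variable $\tau = 1/t$ gives
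\[
M(0) - 2c \leq M(1) \leq (4/\pi)\arctan(e^{-1/2})\,M(0) \leq 0.7\,M(0).
\]
Hence, $M(0) \leq 7c$. \qed

By the maximum principle, the maps $t^au$ into $\C^N$ are then uniformly bounded on the unit disc, and form a normal family. Elsewhere, we have $C^0$ bounds and energy bounds, and exactness rules out bubbling. Laurent expansion defines a continuous map
\[
\ev: \K(x) \longrightarrow Z^c.
\]
The weight may drop in a limit, but it can't increase, since $Z^c$ is closed. Hence, $\K(x)$ is compact up to the breaking off of Floer trajectories at $t = \infty$. The orbits involved have action in $(-c,1)$. Denote the compactification by $\bar\K(x)$.

\subsection{Thickening}
The spaces $\K(x)$ are usually singular, just like $Z^c$. We embed them into manifolds by relaxing the equation $f = 0$. Fix a holomorphic retraction $\Pi$ from a neighbourhood of $X \subset \C^N$ onto $X$ \cite{dg}. Let $\M(x)$ be the space of pairs $(\gamma,u)$ of the following kind:
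\begin{equation} \label{eq:thick}
\left\{
\begin{aligned}
& \text{$t^a\gamma$ is a holomorphic $W^{1,4}$ map from the unit disc to $\C^N$;} \\
& \text{$f(\gamma)$ is a Laurent polynomial, all of whose exponents are $<q$;} \\
& \text{$u: \{|t| \geq 1\} \rightarrow X$ is as in \eqref{eq:hybrid};} \\
& \text{$u = \Pi(\gamma)$ on the unit circle.}
\end{aligned}
\right.
\end{equation}
Laurent expansion gives a map $\ev: \M(x) \rightarrow P$. If $\ev(\gamma,u) \in Z^c$, then $f(\gamma) = 0$. Hence,
\[
\K(x) = \ev^{-1}(Z^c).
\]

\begin{lemma} \label{th:fredholm}
After an arbitrarily small generic perturbation of the equation on $\{|t| > 1\}$, a neighbourhood of $\K(x)$ in $\M(x)$ is a manifold of dimension $\deg(x) + 2(Na+dq)$, oriented relative to the orientation line of $x$.
\end{lemma}

\proof Suppose that $f(\gamma) = 0$. If $g$ is holomorphic and $O(t^q)$, then $\xi(\gamma)g$ is holomorphic, and $df$ maps it to $g$. Hence, the first two conditions in \eqref{eq:thick} define a Banach manifold near $\gamma$.

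Along the unit circle, a tangent vector $\dot\gamma$ splits into a tangential part $d\Pi(\dot\gamma)$ and a normal part $df(\dot\gamma)$. In the linearization of \eqref{eq:thick}, the tangential part continues to $\{|t| > 1\}$ as a solution of the linearized Floer equation. The normal part continues as a holomorphic function which is $O(|t|^{q-1})$. The linearization is thus equivalent to a Cauchy--Riemann operator on a bundle of rank $N$ over the plane. If one allows no pole, and asks the normal part to decay, that operator has index $\deg(x)$, and its determinant is the orientation line of $x$. Allowing the pole and the growth adds complex vector spaces of dimensions $Na$ and $dq$.

An element of the cokernel is a solution of the adjoint Floer equation on $\{|t| > 1\}$. By unique continuation, compactly supported perturbations of the inhomogeneous term in that region are enough to achieve transversality. \qed

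Solutions of \eqref{eq:thick} for which $f(\gamma)$ is small, and for which $u$ stays in a fixed compact set, have the usual compactness and gluing properties. We restrict throughout to such a neighbourhood of $\bar\K(x)$. Those of its points whose image under $\ev$ is close to $Z^c$ are then close to $\bar\K(x)$.

\subsection{The map}
Take a fine smooth triangulation of $P$, whose dual cells are transverse to all the maps $\ev$. To a generator $x$, associate the sum of all simplices which meet $Z^c$, each multiplied by the intersection number of its dual cell with $\M(x)$. By looking at the ends of one-dimensional intersections, one sees that this is a chain map from the dual of the Floer complex to the singular complex $C_*(P,P \setminus Z^c)$. Its transpose is a chain map
\begin{equation} \label{eq:chain-map}
C^{*+2(Na+dq)}(P,P \setminus Z^c) \longrightarrow \mathit{CF}^*_c(H).
\end{equation}
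The complex dimension of $P$ is $N(a+r)$. Hence, by Alexander duality, \eqref{eq:chain-map} induces a map
\begin{equation} \label{eq:phi-h}
\Phi: \LH^*_c \longrightarrow \HF^*_c(H).
\end{equation}
In more geometric terms, one represents a Borel--Moore homology class by a generic smooth cycle in a small neighbourhood of $Z^c$, and counts the points of $\M(x)$ which evaluate into it.

\begin{lemma} \label{th:natural}
The map \eqref{eq:phi-h} is independent of the auxiliary choices, including $(a,q,r)$. It is compatible with increasing $c$, and with monotone continuation maps between tall Hamiltonians.
\end{lemma}

\proof The proof of Lemma \ref{th:bound} still applies if the Hamiltonian on $\{|t| > 1\}$ is a nondecreasing family of tall ones. For fixed $(a,q,r)$, independence of the choices and compatibility with continuation maps therefore follow from the usual cobordism and gluing arguments. Increasing $c$ just enlarges the set in which the cycles may lie.

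If we increase $r$, the spaces $\M(x)$ remain the same, and the cycle is replaced by its preimage. If we increase $q$ by one, the old space $\M(x)$ is the zero set of the $t^q$-coefficient of $f(\gamma)$ inside the new one, while the cycle is replaced by its intersection with the zero set of the same function. If we increase $a$ by one, the old space is the preimage of $P(a,r) \subset P(a+1,r)$ inside the new one, and the cycle remains the same. In the last two cases, regularity of the old space means that it is cut out transversally, and its normal bundle has the complex orientation. In all three cases, we are counting the same points with the same signs. \qed

For any Liouville domain $W \subset X$ with completion $\hat{X}$, there are tall Hamiltonians which vanish on $W$. We therefore get maps
\begin{equation} \label{eq:phi-w}
\Phi: \LH^*_c \longrightarrow \SH^*_c(W),
\end{equation}
compatible with restriction and with increasing $c$. In view of \eqref{eq:lh-limit}, their direct limit is a map $\Phi: \LH^*(X) \rightarrow \SH^*(X)$.

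\section{Comparison results} \label{sec:comparison}

\subsection{Outline}
We can now state the main result precisely.

\begin{theorem} \label{th:main}
For every smooth affine complete intersection $X$, the map $\Phi: \LH^*(X) \rightarrow \SH^*(X)$ is an isomorphism.
\end{theorem}

We will deduce it from an approximate statement about each finite level of the filtration.

\begin{proposition} \label{th:finite}
For each $c$, there is a Liouville domain $W$ with $W_0 \subset W \subset X$, and a factorization
\[
\SH^*_c(W) \longrightarrow G^* \longrightarrow \SH^*_{c+1}(W)
\]
of the natural map, such that the composition of the first arrow with \eqref{eq:phi-w} is an isomorphism $\LH^*_c \rightarrow G^*$.
\end{proposition}

The group $G^*$ is the cohomology of a Floer complex whose generators are the triples $(v,p,o)$ from Section \ref{subsec:break}. The three terms of their action \eqref{eq:actions} correspond to three successive ways of filtering $Z^c$:
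\begin{center}
\begin{tabular}{l|l}
periodic orbits & formal loops \\ \hline
$\kappa(v)$ & the weight \\
$m_v(e_p)$ & the value of $h_I$ at the centre \\
$\eta\,\sigma(o)$ & the value of $\sigma$ on the arguments of the leading term
\end{tabular}
\end{center}
We first choose the Hamiltonians. Then, we show that \eqref{eq:chain-map} is triangular with respect to these filtrations, with diagonal entries $\pm 1$. The last step is the passage to the limit $c \rightarrow \infty$.

\subsection{The choice of Hamiltonians} \label{subsec:choice}
Take $H = \epsilon h$ and $H_\eta$ as in Section \ref{sec:infinity}, and set $W = \{H \leq 1/4\}$. For small $\epsilon$, this is a Liouville domain. It contains $W_0$ and the support of $H_\eta - H$. By Lemma \ref{th:gradient}, we may also assume that $H - Y(H) < -c$ near $\partial W$.

An {\em extension} is an admissible Hamiltonian $\hat{H}$ which agrees with $H_\eta$ in a neighbourhood of $W$, and which outside $W$ is time-independent, greater than $1/4$, and satisfies
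\begin{equation} \label{eq:steep}
\hat{H} - Y(\hat{H}) < -c.
\end{equation}
If functions $H_0 \leq H_1$ satisfy \eqref{eq:steep}, so does $(1-\chi)H_0 + \chi H_1$, for any cutoff function with $Y(\chi) \geq 0$. Applying this with $H_1$ an affine function of a radial coordinate, of large slope, one sees that extensions exist and form a directed set. One also sees that they dominate all admissible Hamiltonians which are $\leq 0$ on $W$.

By \eqref{eq:steep}, the complex underlying $\HF^*_c(\hat{H})$ is generated by the triples $(v,p,o)$. A monotone continuation map between two extensions is the identity plus terms which strictly increase the action. Hence,
\[
G^* = \HF^*_c(\hat{H})
\]
is independent of the extension, and receives a map from $\SH^*_c(W)$. Since $\hat{H} - 1 \leq 0$ on $W$, it maps to $\SH^*_{c+1}(W)$. This is the factorization in Proposition \ref{th:finite}.

To describe the map $\LH^*_c \rightarrow G^*$, we need a tall Hamiltonian. Let $\varrho$ be the radial coordinate of $W$. Fix $1 < \varrho_1 < \varrho_2 < \varrho_3$ with $\{\varrho \leq \varrho_3\} \subset X$, and fix $R$ such that $\Psi < R$ on that set. Choose an extension which, for $\varrho \in [\varrho_1,\varrho_3]$, has the form $k\varrho + k_0$, where $k$ is large and not a period. We may assume that $\hat{H} \geq H_\eta$ on $\{\varrho \leq \varrho_3\}$. Let $H^\flat \leq \hat{H}$ be equal to $\hat{H}$ for $\varrho \leq \varrho_2$, a concave nondecreasing function of $\varrho$ from there on, and constant for $\varrho \geq \varrho_3$. If $k$ is large, $H^\flat$ is tall, and
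\begin{equation} \label{eq:dominates}
H^\flat \geq H_\eta \quad \text{on $\{\Psi \leq R+7c\}$.}
\end{equation}
In the Floer complexes, we use almost complex structures which are of contact type for $\varrho \in [\varrho_1,\varrho_2]$.

Besides the $(v,p,o)$, the complex of $H^\flat$ has generators coming from the concave part. By concavity, their action is greater than $k_0$. No Floer trajectory can have such an orbit $x'$ as input, and some $(v,p,o)$ as output. Indeed, by the integrated maximum principle \cite[Lemma 7.2]{as}, the part of the trajectory outside a generic level $\varrho \in (\varrho_1,\varrho_2)$ would have energy at most $k_0 - \A(x') < 0$. The same principle shows that trajectories between two orbits of the form $(v,p,o)$ remain inside that level. Both statements also hold for a monotone homotopy from $H^\flat$ to $\hat{H}$. Hence, the complex of $\hat{H}$ is a quotient of that of $H^\flat$, and the continuation map is the projection.

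The outcome is that $\LH^*_c \rightarrow G^*$ is obtained from the spaces $\M(x)$ for $H^\flat$, using only the generators $x = (v,p,o)$. Their compactifications involve only generators of the same kind.

\subsection{Solutions of low energy}
For now, we leave \eqref{eq:hybrid} unperturbed, and use the complex structure of $X$ near the orbits. For each $x = (v,p,o)$, we then have a {\em standard solution} $u_x \in \K(x)$. It consists of the disc $\gamma_x$, continued by the stationary solution at $x$.

\begin{lemma} \label{th:triangular}
Take $\epsilon$ small, and then $\eta$ small. Let $x = (v,p,o)$ and $u \in \K(x)$.

(i) The weight of $u$ is at least $\kappa(v)$.

(ii) If $u$ has type $v$, its centre satisfies $h_I(u(0)) < e_p + \delta_0$.

(iii) If $u$ has type $v$ and centre in $B_p$, the arguments $\vartheta$ of its leading term satisfy $\sigma(\vartheta) \leq \sigma(o)$. Equality holds only for $u = u_x$.
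\end{lemma}

\proof Let $\gamma$ be the restriction of $u$ to the unit disc, and $\kappa$ its weight. As in Section \ref{sec:infinity}, $\A$ and $\A_\eta$ refer to $H$ and $H_\eta$. From \eqref{eq:monotone}, Lemma \ref{th:bound} and \eqref{eq:dominates}, we get
\begin{equation} \label{eq:chain}
-\kappa \leq \A(\gamma) \leq \A_\eta(\gamma) \leq -\kappa(v) + m_v(e_p) + \eta\,\sigma(o).
\end{equation}
The sum of the last two terms is smaller than the gaps between weights below $c$, which proves (i). Part (ii) follows from Proposition \ref{th:disc}.

For (iii), we first show that $\gamma$ lies in the neighbourhood from Lemma \ref{th:local}. Take a sequence of solutions of type $v$, with centres in $B_p$ and with $\eta \rightarrow 0$. By Lemma \ref{th:bound}, a subsequence of their discs converges. The limit has weight $\leq \kappa(v)$, and satisfies \eqref{eq:chain} with $\eta = 0$. It therefore has type $v$. By \eqref{eq:arc}, this implies that the convergence is uniform as maps to $\bar{X}$, and the limit again has its centre in $B_p$. By Proposition \ref{th:disc}, it is a standard disc. The functions $z_j/t^{v_j}$ converge uniformly as well, by the maximum principle. This proves the claim.

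Comparing Lemma \ref{th:local} with \eqref{eq:chain} gives $\sigma(\vartheta) \leq \sigma(o)$. If equality holds, then it holds on the right in \eqref{eq:monotone}. In that case, $u$ is stationary on $\{|t| \geq 1\}$, and hence equal to $u_x$. \qed

For $x = (v,p,o)$, let $\Sigma_x \subset Z_v$ be the set of points whose centre lies in the interior of $B_p$, and for which $\vartheta$ lies in the ascending manifold of $o$. By Lemma \ref{th:strata}, this is a submanifold of $P$.

\begin{lemma} \label{th:transverse}
The space $\M(x)$ is regular at $u_x$, and the derivative of $\ev$ at that point induces an isomorphism from $T\M(x)$ to the normal space of $\Sigma_x$ in $P$.
\end{lemma}

\proof First consider only those variations of $u_x$ which remain in $X$ and preserve the type. We use the coordinates $(y,\varphi)$, extended to $|t| \geq 1$ by $z_j = (t/|t|)^{v_j}e^{\varphi_j}$. The linearized operator $\mathcal{D}$ acts on functions defined on the whole plane. It is $\bar\partial$ on the disc. On the outside, it has an additional constant zero order term $S$, given by the Hessian of $F_v + \eta\sigma$. We claim that $\mathcal{D}$ is invertible if its domain is restricted by \eqref{eq:constraint}.

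To compute the index, split $\mathcal{D}$ into its rotationally invariant part and the complement. In the invariant part, the decaying solutions correspond to the negative eigenspace of $S$, which is complementary to \eqref{eq:constraint}. Next, all eigenvalues of $iS$ are small. This is because the $y$-block of $S$ is small, while the $\varphi$-block of $iS$ is nilpotent for $\eta = 0$. Hence, on the non-invariant part, one can scale $S$ to zero through Fredholm operators, and the index is zero. To prove injectivity, take an element of the kernel. Along the outside part, the second variation of the action is nondecreasing and converges to zero. It is therefore $\leq 0$ on the unit circle. By Lemma \ref{th:local}, the element vanishes. This proves the claim.

Now take a solution $(\dot\gamma,\dot{u})$ of the linearization of \eqref{eq:thick}, such that $\dot\gamma \bmod t^r$ is tangent to $\Sigma_x$. By Lemma \ref{th:strata}, $df(\dot\gamma) = O(t^q)$, and hence $df(\dot\gamma) = 0$. The term $g$ in that lemma is then $O(t^{r-Ca})$. Thus, $\dot\gamma$ is tangent to $X$, and agrees to very high order with a deformation which preserves the type and satisfies \eqref{eq:constraint}. It is then itself such a deformation. By injectivity of $\mathcal{D}$, it vanishes.

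For surjectivity, take any vector in $P$, represented by a Laurent polynomial $\dot\gamma$. Let $g$ be the part of $df(\dot\gamma)$ of order $\geq q$. Subtracting $\xi(\gamma_x)g$ does not change the class of $\dot\gamma$ modulo $T\Sigma_x$, and makes it satisfy the linearization of the second condition in \eqref{eq:thick}. Extend its tangential part to $\{|t| \geq 1\}$ with compact support. By surjectivity of $\mathcal{D}$, we can add a variation satisfying \eqref{eq:constraint}, so that the sum solves the linearized Floer equation with any prescribed right hand side. This proves both regularity and surjectivity onto the normal space. \qed

\subsection{The filtration}
Order the generators $x_1,\dots,x_l$ by decreasing action. This is the lexicographic order of $(\kappa(v),-e_p,-\sigma(o))$. Set $C_0 = \emptyset$. For $x_k = (v,p,o)$, define closed subsets of $Z^c$ by
\begin{align*}
C_k^- & = C_{k-1} \cup \{\gamma \in Z_v : h_I(\gamma(0)) \geq e_p + \delta_0\}, \\
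C_k & = C_k^- \cup \{\gamma \in Z_v : \gamma(0) \in B_p,\; \sigma(\vartheta) \geq \sigma(o)\}.
\end{align*}
If $x_k$ is the last generator of type $v$, then $p$ and $o$ are global minima, so $C_k$ consists of all points of weight $\leq \kappa(v)$. This shows inductively that the subsets are indeed closed, and that $C_l = Z^c$.

\begin{lemma} \label{th:cells}
The Borel--Moore homology of $C_k^- \setminus C_{k-1}$ is zero. That of $C_k \setminus C_k^-$ is a single copy of $\Z$, generated by the closed submanifold $\Sigma_{x_k} \setminus C_k^-$.
\end{lemma}

\proof Both sets are preimages of subsets of $N_I$. For a holomorphic submersion with contractible fibres, the compactly supported direct image of the constant sheaf is a shift of the constant sheaf. Hence, by Lemma \ref{th:strata}, it is enough to prove the corresponding statements in $N_I$.

The first set is empty unless $o$ is the maximum of $\sigma$. In that case, it is the restriction of the bundle $N_I$ to a subset of $D_I^\circ$. If $p$ is the highest critical point, that subset is the product of a level set and $[0,\infty)$. Otherwise, let $p'$ be the next higher critical point. The subset is then the complement of $\{h_I \geq e_{p'}+\delta_0\} \cup B_{p'}$ in $\{h_I \geq e_p+\delta_0\}$. By Morse theory, this is the complement of a proper deformation retract. In both cases, the Borel--Moore homology vanishes.

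The second set is the product of the interior of $B_p$, a copy of $\R^I$, and the part of the torus where $\sigma$ lies between $\sigma(o)$ (inclusive) and the next critical value (exclusive). By Morse theory, the Borel--Moore homology of the last factor is $\Z$, generated by the ascending cell of $o$. \qed

\proof[Proof of Proposition \ref{th:finite}]
By Lemma \ref{th:triangular}, the only point of $\K(x_k)$ which evaluates into $C_k$ is $u_{x_k}$, and its image lies in $\Sigma_{x_k} \setminus C_k^-$. A broken solution in $\bar\K(x_k)$ has its principal component in $\K(x_{k'})$ for some $k' > k$, so it does not evaluate into $C_k$. Now make the small perturbation of the inhomogeneous term and almost complex structures which is needed for transversality. By compactness and Lemma \ref{th:transverse}, the following remains true: $\ev(\bar\K(x_k))$ is disjoint from $C_k^-$; the broken solutions avoid $C_k$; and $\M(x_k)$ meets $\Sigma_{x_k}$ transversally in a single point.

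If the triangulation used to define \eqref{eq:chain-map} is fine enough, that map therefore sends $C^*(P,P \setminus C_k^-)$ to the subcomplex spanned by $x_1,\dots,x_{k-1}$, and $C^*(P,P \setminus C_k)$ to the one spanned by $x_1,\dots,x_k$. The cohomology of the successive quotients on the left is given by Lemma \ref{th:cells}. Those for $C_k^- \setminus C_{k-1}$ are acyclic. On the others, the induced map
\[
\Z = H^{\BM}_*(C_k \setminus C_k^-) \longrightarrow \Z\,x_k
\]
is the intersection number of $\M(x_k)$ with $\Sigma_{x_k}$, which is $\pm 1$. Hence, $\LH^*_c \rightarrow G^*$ is an isomorphism. \qed

\subsection{The limit}
\proof[Proof of Theorem \ref{th:main}]
Let $\Lambda$ be as in \eqref{eq:lambda}. Any class in $\SH^*(X)$ comes from $\SH^*_c(\Lambda W_0)$ for some $c$. Take $W$ as in Proposition \ref{th:finite}. Since $W \subset \Lambda W_0$, the class comes from an element of $\SH^*_c(W)$. That element has the same image in $G^*$ as $\Phi(\alpha)$, for some $\alpha \in \LH^*_c$. The two then agree in $\SH^*_{c+1}(W)$. This proves surjectivity.

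Now suppose that $\alpha \in \LH^*_c$ maps to zero in $\SH^*(X)$. After increasing $c$, we may assume that it maps to zero in $\SH^*_c(W_0)$. Choose $c' \geq \Lambda c$, and take $W$ as in Proposition \ref{th:finite} for $c'$. Since $\Lambda^{-1}W \subset W_0$, the image of $\alpha$ in $\SH^*_c(\Lambda^{-1}W)$ vanishes. By \eqref{eq:scaling}, so does its image in $\SH^*_{c'}(W)$. But $\LH^*_{c'} \rightarrow \SH^*_{c'}(W)$ is injective. Hence, $\alpha$ becomes zero in $\LH^*_{c'}$. \qed

We conclude with the consequences mentioned in the Introduction.

\begin{corollary}
$\SH^*(X) = 0$ if and only if, for some $a$ and $r \gg q \gg a$, the fundamental class of the smooth subvariety $Z(0,q,r) \subset Z(a,q,r)$ vanishes in Borel--Moore homology.
\end{corollary}

\proof If $c$ is smaller than all positive weights, one can take $a = 0$. Then, \eqref{eq:phi-w} counts planes passing through a cycle in $X$, and is the ordinary PSS map \cite{pss}. In particular, it sends the fundamental class to the unit. A unital ring vanishes if and only if its unit does. \qed

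\begin{corollary}
The equations of $X$ exhibit each $\SH^k(X;\Q)$ as a direct limit of mixed Hodge structures. If $X'$ is obtained from $X$ by applying a field automorphism of $\C$ to the coefficients of $f$, then
\[
\SH^*(X;\Z/m) \iso \SH^*(X';\Z/m) \quad \text{for all $m \geq 2$.}
\]
\end{corollary}

\proof The direct system defining $\LH^k(X)$ is built from pushforwards along closed embeddings, and pullbacks along the algebraic projections with fibres $\C^d$ and $\C^N$ from Section \ref{subsec:truncated}. After a Tate twist by $Nr-dq$, these are morphisms of mixed Hodge structures. With finite coefficients, the entire system can be defined in terms of \'etale Borel--Moore homology. An automorphism of $\C$ identifies the schemes involved, as well as the morphisms between them. \qed

\end{document}
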